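\documentclass{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\newtheorem{pprop}{Proposition}
\newtheorem{teo}[pprop]{Theorem}
\newtheorem{plem}[pprop]{Lemma}
\newtheorem{pcor}[pprop]{Corollary}
\newtheorem{pclaim}{Claim}

\theoremstyle{definition}
\newtheorem{pnot}[pprop]{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}

\title{Groups Definable in Expansions of Presburger Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
An expansion of $(\N,<)$ either interprets B\"uchi arithmetic, or all the groups it interprets are finitely generated and abelian-by-finite. If it is NIP, the groups interpretable in any model of its theory are abelian-by-finite. If it interprets an infinite field, it interprets full arithmetic.
\end{abstract}

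\section{Introduction}
Onshuus and Vicar\'ia \cite{OV} showed that a group definable in a model of Presburger arithmetic is abelian-by-finite. Acosta L\'opez \cite{A} classified these groups up to finite index, as extensions of a bounded group by a power of the ambient $Z$-group. Both papers rely on cell decomposition. We show that the algebraic content of their classification holds in every tame expansion of Presburger arithmetic, and we find the exact point at which it fails. Our main results are Theorems \ref{trichotomy}, \ref{fields} and \ref{nip}. The first two say that for an arbitrary expansion $\M$ of $(\N,<)$:
\begin{enumerate}
\item $\M$ interprets an infinite group if and only if it interprets Presburger arithmetic.
\item $\M$ interprets a group other than the finitely generated abelian-by-finite ones if and only if it interprets B\"uchi arithmetic.
\item $\M$ interprets an infinite field if and only if it interprets $(\N,+,\times)$.
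\end{enumerate}
In particular an infinite group has an NIP, or NTP$_2$, expansion by an order of type $\omega$ exactly when it is finitely generated and abelian-by-finite. Theorem \ref{nip} treats all models of the theory of an NIP expansion. There each interpretable group has a definable abelian subgroup of finite index, built from finitely many definable $Z$-groups and a bounded group, and elementarily equivalent to a group definable in a $Z$-group. For Presburger arithmetic itself \cite{A} is finer, since it determines a finite index subgroup up to definable isomorphism. We do not obtain such a description in general.

NIP expansions of Presburger arithmetic are plentiful, see \cite{LP,T,S}. Hieronymi, Nell and Walsberg \cite{HNW} asked whether an NIP expansion of $(\N,<)$ can interpret an infinite field, and Walsberg \cite{W} conjectured a negative answer. This follows from either Theorem \ref{fields} or Theorem \ref{nip}. The closest earlier results concern the real line. There a somewhere dense set with a definable order of type $\omega$ yields the monadic theory of one successor \cite{HW}, and over the real field it yields $\Z$ \cite{H}. Theorem \ref{fields} also implies the known fact that no infinite field is automatic \cite{KNRS}.

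The proof goes as follows. We translate the order of type $\omega$ by the elements of a definable group and take the closure of the resulting set of orders. If this flow has no finite orbit, we can prescribe independently, at many scales, whether a group element is close to a local minimum of the pattern it sees. This codes finite sets and gives B\"uchi arithmetic. If there is a finite orbit, a subgroup of finite index is definably ordered, and we show that it is $\Z^r$ with the lexicographic order. In a field, multiplication lets us store an arbitrary element at each scale instead of one bit. Finally, to pass to other models we need bounds uniform in parameters, and these come from a version of Jordan's theorem for finite groups with a linear order.

\section{Coding finite sets}
Throughout, $\M$ is an expansion of $(\N,<)$ in an arbitrary language, and definable means definable in $\M$ with parameters. Other models appear only in the last section.

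We order $\N^k$ first by the largest coordinate and then lexicographically. This \emph{canonical order} has type $\omega$, and the word ``least'' refers to it unless another order is named. By taking least representatives we identify interpretable sets with definable ones. For $X\subset\N^k$ we write $X[n]=X\cap[0,n]^k$, a finite initial segment of $X$. As $X$ is finite if and only if $X=X[n]$ for some $n$, finiteness is a definable condition in definable families.

Subsets of $X[n]$ are compared lexicographically: $F<F'$ if the least element of $F\triangle F'$ lies in $F'$. If $F\leq F'$ and $m\leq n$, then $F\cap X[m]\leq F'\cap X[m]$. For a function $f:\N\to\N$, its iterates are denoted $f^j$.

Let $\W=(\N,{\rm Fin}(\N),\in,<)$, where ${\rm Fin}(\N)$ is the set of finite subsets of $\N$. This structure and B\"uchi arithmetic $(\N,+,V_2)$ interpret each other, see \cite{BHMV}. So $\W$ interprets $(\Z,+,<)$ and is interpretable in $(\N,+,\times)$. The formula $x\cap[a,b]=\{c\}$ shows that $\W$ has TP$_2$, and hence the independence property.

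\begin{plem}\label{limit}
Let $\{Q_u\}_{u\in U}$ be a definable family of subsets of a definable set $P$, and let $U_0\supset U_1\supset\cdots$ be a definable family of nonempty subsets of $U$. There is a definable $Y\subset P$ such that for each $n$ some $u\in U_n$ satisfies $Q_u\cap P[n]=Y\cap P[n]$. The formula defining $Y$ depends only on the formulas defining the data.
\end{plem}
\begin{proof}
Call $F\subset P[n]$ good at $n$ if for every $m$ there is $u\in U_m$ with $Q_u\cap P[n]=F$. By the pigeonhole principle good sets exist, and the sets good at $n$ are exactly the traces on $P[n]$ of the sets good at $n+1$. So if $F_n$ is the lexicographically first set good at $n$, then $F_{n+1}\cap P[n]=F_n$. Good sets have the form $Q_u\cap P[n]$, so the $F_n$ form a definable family. Take $Y=\bigcup_nF_n$.
\end{proof}

\begin{plem}\label{finite-sets}
$\M$ interprets $\W$ if and only if there is an infinite definable $D\subset\N$ whose finite subsets form a definable family.
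\end{plem}
\begin{proof}
Such a $D$ gives a copy of $\W$, because $(D,<)\cong(\N,<)$. Conversely, if $\M$ interprets $\W$, some infinite definable $X\subset\N^k$ has its finite subsets forming a definable family. Take images under the map sending a tuple to its largest coordinate.
\end{proof}

It is enough to code finite sets approximately.

\begin{plem}\label{coding}
Let $f:\N\to\N$ be definable and nondecreasing, with $f(n)>n$. Let $\{S_x\}_x$ be a definable family of finite subsets of $\N$. Suppose that whenever $k\geq1$ and $n_1,\dots,n_k$ satisfy $n_{i+1}>f(n_i)$, some $S_x$ is contained in $\bigcup_i[n_i,f(n_i)]$ and meets each of these intervals. Then $\M$ interprets $\W$.
\end{plem}
\begin{proof}
Let $T_x$ be the set of $t\in S_x$ for which there is no $s\in S_x$ with $s<t\leq f(s)$. If $n_{i+1}>f^2(n_i)$ for all $i$, and $x$ is as in the hypothesis, then $T_x=\{t_1,\dots,t_k\}$, where $t_i$ is the first element of $S_x\cap[n_i,f(n_i)]$.

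Let $U_m$ be the set of $x$ such that $T_x\neq\emptyset$, $\min T_x\leq f(0)$, $\max T_x>m$, and consecutive elements $t<t'$ of $T_x$ satisfy
\[f^2(t)<t'\leq f^5(t).\]
Taking $n_1=0$, $n_{i+1}=f^4(n_i)$ and $k$ large shows that $U_m\neq\emptyset$. Apply Lemma \ref{limit} to the family $\{T_x\}$ and the sets $U_m$, and call the resulting definable set $D$. It is nonempty, and each $d\in D$ has a successor $d'$ in $D$ with $f^2(d)<d'\leq f^5(d)$. So $D$ is infinite and the intervals $[d,f(d)]$, $d\in D$, are disjoint. By the hypothesis, the nonempty finite subsets of $D$ all have the form $\{d\in D\mid S_x\cap[d,f(d)]\neq\emptyset\}$, and every set of this form is finite. Now use Lemma \ref{finite-sets}.
\end{proof}

The next lemma is a countable variant of Theorem A of \cite{HW}, and the use of best left approximations is taken from there.

\begin{plem}\label{dense}
If $\M$ defines an infinite dense linear order, then it interprets $\W$.
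\end{plem}
\begin{proof}
Let $(X,\prec)$ be the order. We may assume it has no greatest element. Fix $x_0\in X$ and put $A_n=X[n]\cup\{x_0\}$. For $x\succeq x_0$ let $\ell_n(x)$ be the $\prec$-greatest element of $A_n$ which is $\preceq x$, and let
\[S_x=\{n\geq1\mid \ell_n(x)\neq\ell_{n-1}(x)\}.\]
This set is finite. Let $f(n)$ be the least $m>n$ such that every $a\in A_n$ has a $\prec$-successor in $A_m$, and this successor is not in $A_n$. By density $f$ is well defined, and it is definable and nondecreasing.

Given $n_1,\dots,n_k$ with $n_{i+1}>f(n_i)$, let $x_i$ be the successor of $x_{i-1}$ in $A_{f(n_i)}$, and put $x=x_k$. The interval $(x_{j-1},x_j]$ misses $A_{n_j}$ for each $j$, so $(x_{i-1},x]$ misses $A_{n_i}$. Hence $\ell_n(x)=x_0$ for $n\leq n_1$, and $\ell_n(x)=x_i$ for $f(n_i)\leq n\leq n_{i+1}$, where $n_{k+1}=\infty$. So Lemma \ref{coding} applies.
\end{proof}

\section{Finite orbits in definable flows}
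\begin{pnot}\label{flow}
Let $\Gamma$ be a definable group acting definably on a definable set $P$, and let $Q\subset P$ be definable. The group $\Gamma$ acts by homeomorphisms on the compact space $2^P$ of subsets of $P$. Denote by $\Omega$ the closure of the orbit of $Q$. For $x\in\Gamma$ put
\[\pi_n(x)=xQ\cap P[n].\]
Put $B_0=\{1\}$ and $B_n=\{1\}\cup\Gamma[n]\cup\Gamma[n]^{-1}$ for $n>0$. Let $|a|$ be the least $n$ with $a\in B_n$. Finally, let $E^n_m$ be the set of $z\in\Gamma$ such that for each $b\in B_m$ there is $a\in B_n$ with $\pi_m(abz)=\pi_m(z)$. For fixed $n$ these sets decrease with $m$.
\end{pnot}

\begin{plem}\label{definable-orbit}
$\Omega$ contains a finite orbit if and only if there is $n$ such that $E^n_m\neq\emptyset$ for all $m$. In this case $\Omega$ contains a definable set with finite orbit, given by a formula which depends only on the formulas defining the data.
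\end{plem}
\begin{proof}
Suppose $Y\in\Omega$ has a finite orbit. There is $n$ such that for each $b\in\Gamma$ some $a\in B_n$ satisfies $abY=Y$. Given $m$, every $z$ with $zQ$ close enough to $Y$ lies in $E^n_m$.

Conversely, take the least $n$ for which all $E^n_m$ are nonempty. Lemma \ref{limit} gives a definable $Y$ and elements $z_m\in E^n_m$ with $z_mQ\to Y$. For a fixed $b\in\Gamma$, some $a\in B_n$ satisfies $\pi_m(abz_m)=\pi_m(z_m)$ for infinitely many $m$, and so $abY=Y$. Thus the orbit of $Y$ is contained in the finite set $\{aY\mid a\in B_n\}$.
\end{proof}

The following proposition is the key step. The local minima in its proof play the part of the markers of symbolic dynamics \cite{Kr}.

\begin{pprop}\label{orbit}
If $\Omega$ contains no finite orbit, then $\M$ interprets $\W$.
\end{pprop}
\begin{proof}
Call $x\in\Gamma$ \emph{$n$-minimal} if $\pi_n(x)\leq\pi_n(ax)$ for all $a\in B_n$. An $n$-minimal element is $n'$-minimal for $n'\leq n$. Let $g(n)$ be the least $m>n$ such that:
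\begin{enumerate}
\item[(a)] $B_nB_n\subset B_m$.
\item[(b)] For every $x\in\Gamma$ there is an $n$-minimal element in $B_mx$.
\item[(c)] For every $z\in\Gamma$ there is $w\in B_mz$ with $\pi_m(aw)\neq\pi_m(z)$ for all $a\in B_n$.
\end{enumerate}
Each condition holds for all large $m$. For (b), if $x$ is not $n$-minimal we replace it by an element of $B_nx$ with smaller $\pi_n$, and this can be done at most $2^{|P[n]|}$ times. Condition (c) says that $E^n_m=\emptyset$, so it follows from Lemma \ref{definable-orbit}. The function $g$ is definable and nondecreasing.

Let $\rho_n(x)$ be the least value of $|a|$ among the $a\in B_n$ which minimize $\pi_n(ax)$. We show that Lemma \ref{coding} applies to $f=g^{12}$ and the sets
\[S_{x,N}=\{n\leq N\mid \rho_n(x)>0\text{ and }n\leq g^6(\rho_n(x))\}.\]

Let $n_1,\dots,n_k$ satisfy $n_{i+1}>f(n_i)$. Put $N=n_{k+1}=f(n_k)+1$, $r_0=0$ and $r_i=g^6(n_i)$, so that $r_{i-1}\leq n_i\leq r_i$. We choose elements $x_{k+1},\dots,x_1$, in this order, with $x_i$ being $g(n_i)$-minimal. Let $x_{k+1}$ be any $g(n_{k+1})$-minimal element. Given $x_{i+1}$, by (c) there is $w_i\in B_{g^5(n_i)}x_{i+1}$ such that
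\begin{equation}\label{far}
\pi_{g^5(n_i)}(aw_i)\neq\pi_{g^5(n_i)}(x_{i+1})\quad\text{for all }a\in B_{g^4(n_i)}.
\end{equation}
By (b) there is a $g(n_i)$-minimal $x_i\in B_{g^2(n_i)}w_i$. Put $x=x_1$.

\begin{pclaim}\label{near}
$x\in B_{r_{i-1}}x_i$ for $i\leq k+1$, and $x\in B_{g^3(n_i)}w_i$ for $i\leq k$.
\end{pclaim}
\begin{proof}
The first assertion is trivial for $i=1$. If it holds for $i\leq k$, then (a) gives $x\in B_{n_i}B_{g^2(n_i)}w_i\subset B_{g^3(n_i)}w_i$, and then $x\in B_{g^3(n_i)}B_{g^5(n_i)}x_{i+1}\subset B_{r_i}x_{i+1}$.
\end{proof}

\begin{pclaim}\label{gap}
If $r_{i-1}\leq n\leq n_i$, then the minimum of $\pi_n$ on $B_nx$ is $\pi_n(x_i)$, and $\rho_n(x)\leq r_{i-1}$.
\end{pclaim}
\begin{proof}
By Claim \ref{near} we have $x_i\in B_{r_{i-1}}x\subset B_nx\subset B_{g(n_i)}x_i$. On the last set $x_i$ minimizes $\pi_{g(n_i)}$, and so it minimizes $\pi_n$.
\end{proof}

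By Claim \ref{gap}, no $n\leq n_1$ belongs to $S_{x,N}$. Also, if $1\leq i\leq k$ and $n\in S_{x,N}\cap[r_i,n_{i+1}]$, then $n\leq g^6(r_i)=f(n_i)$. Hence $S_{x,N}\subset\bigcup_{i\leq k}[n_i,f(n_i)]$.

It remains to see that $r_i\in S_{x,N}$ for $1\leq i\leq k$. By Claim \ref{gap} the minimum of $\pi_{r_i}$ on $B_{r_i}x$ is $\pi_{r_i}(x_{i+1})$. By Claim \ref{near} we have $B_{n_i}x\subset B_{g^4(n_i)}w_i$, so by \eqref{far} this minimum is not attained on $B_{n_i}x$. Therefore $\rho_{r_i}(x)>n_i$, and $r_i=g^6(n_i)\leq g^6(\rho_{r_i}(x))$.
\end{proof}

\begin{pcor}\label{ordered}
Suppose $\M$ does not interpret $\W$. Then every definable group $G$ has a definable normal subgroup $H$ of finite index which carries a definable bi-invariant linear order. If $G$ varies in a definable family, so do $H$ and its order.
\end{pcor}
\begin{proof}
Let $\Gamma=G\times G$ act on $P=G\times G$ by $(g,h)(a,b)=(gah^{-1},gbh^{-1})$, and let $Q$ be the canonical order of $G$. Every element of $\Omega$ is a linear order on $G$. By Proposition \ref{orbit} and Lemma \ref{definable-orbit}, some uniformly definable $Y\in\Omega$ has a finite orbit. Let $H$ be the set of $h\in G$ such that $(h,1)$ and $(1,h)$ fix this orbit pointwise, and order $H$ by $Y$.
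\end{proof}

\section{Groups and fields definable in expansions of $(\N,<)$}
\begin{teo}\label{structure}
Suppose $\M$ does not interpret $\W$, and let $G$ be a definable group. Then $G$ has a definable normal subgroup $H$ of finite index, with a definable order, which is isomorphic as an ordered group to the lexicographic power $\Z^r$ for some $r\geq0$. The convex subgroups of $H$ are definable.
\end{teo}
\begin{proof}
Take $H$ as in Corollary \ref{ordered}. We define convex normal definable subgroups $1=C_0<C_1<\cdots$ of $H$. Suppose $C_i\neq H$. Then $H/C_i$ is a nontrivial definable ordered group. By Lemma \ref{dense} it is not dense, so it has a smallest positive element. Conjugation preserves the order, so this element is central. The cyclic group it generates is convex. It is also definable, as it consists of the $h$ with only finitely many elements between $1$ and $h$. Let $C_{i+1}$ be its preimage in $H$, and let $a_{i+1}$ be a positive generator of $C_{i+1}$ modulo $C_i$.

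\begin{pclaim}
Each $C_i$ is central in $H$.
\end{pclaim}
\begin{proof}
We use the argument of Malcev \cite{M}. Suppose $C_i$ is central and $a=a_{i+1}$ is not, say $z=[a,b]\neq1$. All commutators $[a,y]$ lie in $C_i$, so they are central. Hence $[a,b^l]=z^l$, and $[x,y]=[a,y]^k$ whenever $x\in a^kC_i$ and $y\in H$. It follows that $\{[x,b]\mid x\in C_{i+1}\}$ is the infinite cyclic group generated by $z$. On this definable group the formula
\[\exists x\in C_{i+1}\ \exists y\in H\ \big([x,b]=u\wedge[a,y]=v\wedge[x,y]=w\big)\]
defines the graph of $(z^k,z^l)\mapsto z^{kl}$. So $\M$ interprets the ring $\Z$, and hence $\W$, a contradiction.
\end{proof}

Let $A$ be the centre of $H$ and $A^2$ its subgroup of squares. By Corollary \ref{ordered} the definable group $A/A^2$ has an orderable, hence torsion-free, subgroup of finite index. So $A/A^2$ is finite.

The images of the $a_i$ in $A/A^2$ are linearly independent over $\mathbb{F}_2$. Indeed, if $h^2\in a_iC_{i-1}$, then $h\in C_i$ by convexity, and $a_i$ is a square in $C_i/C_{i-1}$, which is absurd. So the chain stops at some $C_r=H$. Then $H$ is free abelian on $a_1,\dots,a_r$, it is ordered lexicographically, and its convex subgroups are the $C_i$.
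\end{proof}

\begin{teo}\label{trichotomy}
For an expansion $\M$ of $(\N,<)$ exactly one of the following holds.
\begin{enumerate}
\item Every group interpretable in $\M$ is finite.
\item $\M$ interprets $(\Z,+,<)$, and the groups interpretable in $\M$ are, up to isomorphism, exactly the finitely generated abelian-by-finite groups.
\item $\M$ interprets B\"uchi arithmetic.
\end{enumerate}
If $\M$ is NIP or NTP$_2$, then 1) or 2) holds.
\end{teo}
\begin{proof}
In case 3) the structure $\M$ interprets ${\rm Fin}(\N)$ with symmetric difference, a group which is not finitely generated. So the cases exclude each other. Suppose 1) and 3) fail. By Theorem \ref{structure} every interpretable group is finitely generated and abelian-by-finite, and for an infinite one the subgroup $C_1$ is a copy of $(\Z,+,<)$. Conversely, an extension of a finite group $F$ by $\Z^r$ is definable in $(\Z,+)$ on the set $\Z^r\times F$, by a law of the form $(u,s)(v,t)=(u+A_sv+c_{s,t},st)$ with integer matrices $A_s$. So 2) holds. The last assertion holds because $\W$ has TP$_2$.
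\end{proof}

\begin{pcor}
For an infinite group $G$ the following are equivalent: $G$ is finitely generated and abelian-by-finite; $(G,\cdot,<)$ is NIP for some order $<$ of type $\omega$; $(G,\cdot,<)$ is NTP$_2$ for some such order; $(G,\cdot,<)$ does not interpret $\W$ for some such order.
\end{pcor}
\begin{proof}
A finitely generated abelian-by-finite group, with its canonical order, is definable in Presburger arithmetic, which is NIP. For the return to the first condition apply Theorem \ref{structure} to $\M=(G,\cdot,<)$.
\end{proof}

We turn to fields. In the next two statements the sets $B_n$ are those of Notation \ref{flow} for the additive group of the field.

\begin{plem}\label{neighbourhoods}
Let $K$ be an infinite definable field. There are an infinite definable $R\subset K$ and sets $K\supset U_0\supset U_1\supset\cdots$, whose intersection $\Sigma$ is an additive subgroup, with the following properties.
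\begin{enumerate}
\item If $a\in U_n$, then $a+U_m\subset U_n$ for all large $m$.
\item If $a\notin\Sigma$, then $(a+U_m)\cap U_m=\emptyset$ for all large $m$.
\item Given $n$ and a finite $F\subset R$, for all large $l$ there is $c\in K$ such that $cF\subset U_n+B_l$, and $c(b-b')\notin\Sigma+B_l+B_l$ for all distinct $b,b'\in F$.
\item There is a formula $\theta(h,n;z)$ such that, for any finite set of pairs $(h,n)$, some $z$ makes $\theta(h,n;z)$ equivalent to $h\in U_n$ for all these pairs.
\end{enumerate}
\end{plem}
\begin{proof}
Let $(K,+)$ act diagonally on $P=K^2$, and let $Q$ be the canonical order of $K$.

Suppose first that $\Omega$ has no finite orbit. Choose $Y$ in a minimal nonempty closed invariant subset of $\Omega$, and put $R=K$ and
\[U_n=\{h\in K\mid (h+Y)\cap P[n]=Y\cap P[n]\}.\]
Then $\Sigma$ is the stabilizer of $Y$, and it has infinite index. Items 1) and 2) follow from the continuity of translation by $a$. For 4), replace $Y$ by a translate $z+Q$ close enough to it.

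For 3), minimality and compactness give $U_n+B_l=K$ for all large $l$. If $b\neq b'$ and $a\in K$, the set of $c$ with $c(b-b')\in a+\Sigma$ is a coset of the subgroup $(b-b')^{-1}\Sigma$, which has infinite index. By B.~H.~Neumann's lemma \cite{N}, finitely many cosets of subgroups of infinite index cannot cover a group. So a suitable $c$ exists.

Suppose now that $\Omega$ has a finite orbit. By Lemma \ref{definable-orbit} there is a definable linear order $\prec$ on $K$ which is invariant under an additive subgroup of finite index. This subgroup is infinite and torsion-free, so $K$ has characteristic $0$. Then $(K,+)$ is divisible, so the subgroup is all of $K$ and $\prec$ is dense. Let $U_n$ be the interval $(-\varepsilon_n,\varepsilon_n)$, where $\varepsilon_n$ is the smallest positive element of $B_n$ for $\prec$, and put $U_n=K$ if $B_n=\{0\}$. These sets form a definable basis of open neighbourhoods of $0$. So $\Sigma=0$, and 1), 2) and 4) hold.

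Let $R$ be the set of $b\in K$ such that $c\mapsto cb$ is continuous at $0$ in the order topology. It is definable and contains the integers. Any nonzero $c$ close enough to $0$ satisfies 3).
\end{proof}

\begin{teo}\label{fields}
An expansion $\M$ of $(\N,<)$ interprets an infinite field if and only if it interprets $(\N,+,\times)$. In particular, an infinite field with an order of type $\omega$ has undecidable theory, however the order is chosen.
\end{teo}
\begin{proof}
The structure $(\N,+,\times)$ interprets $\mathbb{Q}$. Conversely, let $K$ be an infinite definable field. Its additive group is not finitely generated, so $\M$ interprets $\W$ by Theorem \ref{structure}. Take $D$ as in Lemma \ref{finite-sets}, and $R$, $U_n$, $\Sigma$ as in Lemma \ref{neighbourhoods}.

\begin{pclaim}\label{sequences}
There is a definable family of relations which contains, for each finite sequence $b_1,\dots,b_k$ in $R$, a set $\{(n_i,b_i)\mid 1\leq i\leq k\}$ with $n_1<\dots<n_k$ in $D$.
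\end{pclaim}
\begin{proof}
Choose $m$ such that $F=R[m]$ contains all the $b_i$. We choose elements
\[n_1<l_1<p_1<n_2<\dots<l_k<p_k<n_{k+1}\]
of $D$, starting with any $n_1$ and with $s_0=0$. Given $n_i$, take $l_i$ such that item 3) of Lemma \ref{neighbourhoods} holds for $n_i$, $F$ and $l_i$, and let $c_i$ be the least witness. Choose
\[h_i\in U_{n_i}\cap(c_ib_i+B_{l_i}),\]
put $s_i=s_{i-1}+h_i$, and take $p_i$ with $s_i\in B_{p_i}$. By items 1) and 2) we can take $n_{i+1}$ such that $h_i+U_{n_{i+1}}\subset U_{n_i}$, and $(a+U_{n_{i+1}})\cap U_{n_{i+1}}=\emptyset$ for all $a\in(B_{p_i}+B_{p_i})\setminus\Sigma$.

Put $x=s_k$. Downward induction on $i$ gives $x-s_i\in U_{n_{i+1}}$. Let $s'_0=0$, and for $i\geq1$ let $s_i'$ be the least element of $B_{p_i}$ with $x-s'_i\in U_{n_{i+1}}$. By the choice of $n_{i+1}$ we have $s_i-s'_i\in\Sigma$. So, by the choice of $c_i$, the element $b_i$ is the unique $b\in F$ such that
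\[s'_i-s'_{i-1}\in c_ib+B_{l_i}+\Sigma.\]

Thus one fixed formula defines the map $n_i\mapsto b_i$ from $x$, $m$, the finite subsets $\{n_i\}$, $\{l_i\}$, $\{p_i\}$ of $D$, and the predicates $h\in U_n$ and $h\in\Sigma$. The three finite sets are given by parameters. Only finitely many instances of the two predicates matter, since the search for $c_i$ stops at $c_i$ and all other searches are over finite sets. So we may replace $\Sigma$ by $U_N$ for a large $N$, and then replace $h\in U_n$ by $\theta(h,n;z)$ for a suitable $z$. The result is a formula of $\M$, independent of the sequence, with additional parameters $N$ and $z$.
\end{proof}

A finite subset of $R^3$ can be listed as a sequence in $R$, with a finite subset of $D$ marking where each triple starts. So by Claim \ref{sequences} one definable family $\mathcal{F}$ of subsets of $R^3$ contains all the finite ones. Identify $R$ with $\N$ through its canonical order. Then $a+b=c$ if and only if $(a,b,c)$ belongs to some $X\in\mathcal{F}$ in which every triple has the form $(u,0,u)$, or the form $(u,v+1,w+1)$ with $(u,v,w)\in X$. Multiplication is defined in the same way from its recursion equations.
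\end{proof}

\section{Groups definable in NIP expansions of Presburger arithmetic}
In a nonstandard model there are also infinite bounded groups, which come from definable families of finite groups. To control them we use Haussler's packing theorem \cite{Ha} in the following form. For every $d$ and $\varepsilon>0$ there is $m$ such that any nonempty family of sets of VC-dimension at most $d$, in a finite probability space with measure $\mu$, has members $E_1,\dots,E_m$ such that each member $E$ satisfies $\mu(E\triangle E_i)\leq\varepsilon$ for some $i$.

The use of approximate stabilizers below comes from arithmetic regularity for sets of bounded VC-dimension \cite{AFZ,CPT}, and the last step is Bogolyubov's argument.

\begin{plem}\label{jordan}
For every $d$ there is $n$ with the following property. Let $F$ be a finite group with a linear order $<$, such that the sets $E_{a,b}=\{x\in F\mid ax<bx\}$ form a family of VC-dimension at most $d$. Then $F$ embeds in the unitary group ${\rm U}(n)$.
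\end{plem}
\begin{proof}
Let $\mu$ be the uniform probability measure on $F$ and $\mathcal{E}$ the family of the sets $E_{a,b}$. This family is invariant under left translation, as $gE_{a,b}=E_{ag^{-1},bg^{-1}}$. So
\[\|g\|=\max_{E\in\mathcal{E}}\mu(gE\triangle E)\]
is subadditive, and invariant under inversion and conjugation.

\begin{pclaim}\label{nss}
Every nontrivial subgroup $L\leq F$ contains an element $h$ with $\|h\|\geq1/4$.
\end{pclaim}
\begin{proof}
Put $q=|L|\geq2$. Fix $x\in F$, and for $a\in L$ let $r(a)$ be the number of $b\in L$ with $bx<ax$. This is a bijection from $L$ to $\{0,\dots,q-1\}$. For $a,h\in L$, the number of $b\in L$ with $bhx<ahx$ is $r(ah)$. So for at least $|r(a)-r(ah)|$ elements $b\in L$, exactly one of $x$ and $hx$ lies in $E_{b,a}$. The mean of $|r(a)-r(ah)|$ over $a,h\in L$ is $(q^2-1)/(3q)\geq q/4$. Averaging also over $x$, we find $a,b,h\in L$ with $\mu(E_{b,a}\triangle h^{-1}E_{b,a})\geq1/4$.
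\end{proof}

Let $A=\{g\mid\|g\|\leq1/20\}$ and $\alpha=\mu(A)$. Take $E_1,\dots,E_m\in\mathcal{E}$ from the packing theorem with $\varepsilon=1/80$. To each $g\in F$ attach a map $j$ of $\{1,\dots,m\}$ to itself such that $\mu(gE_i\triangle E_{j(i)})\leq\varepsilon$ for all $i$. If $g$ and $g'$ have the same map, then $\mu(gE\triangle g'E)\leq4\varepsilon$ for all $E\in\mathcal{E}$, so $g^{-1}g'\in A$. Hence $\alpha\geq m^{-m}$.

Consider the self-adjoint operator $T\phi(x)=\int 1_A(xy^{-1})\phi(y)\,d\mu(y)$ on $L^2(F,\mu)$. It commutes with the right translations $R_g\phi(x)=\phi(xg)$. The squares of its eigenvalues sum to $\alpha$, and constant functions have eigenvalue $\alpha$. Let $V$ be the sum of the eigenspaces with $|\lambda|\geq\alpha^2/2$. Then $V$ is a unitary representation of $F$, of dimension at most $4/\alpha^3\leq4m^{3m}$.

Suppose $g$ acts trivially on $V$. The trace of $T^4R_g$ on $V$ is at least $\alpha^4$. Its trace on $V^\perp$ has absolute value at most $(\alpha^2/2)^2\alpha<\alpha^4$. So the total trace is nonzero. But this trace equals $\int\kappa(xgx^{-1})\,d\mu(x)$, where $\kappa$ is the fourfold convolution of $1_A$. Hence a conjugate of $g$ is a product of four elements of $A$, and $\|g\|\leq1/5$. By Claim \ref{nss} the representation $V$ is faithful.
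\end{proof}

We recall three classical facts. By Jordan's theorem, a finite subgroup of ${\rm U}(n)$ has a normal abelian subgroup whose index is bounded in terms of $n$. Such a subgroup is diagonalizable, so it is generated by $n$ elements. By Minkowski's theorem, the order of a finite subgroup of ${\rm GL}_r(\Z)$ is bounded in terms of $r$. By Schur's theorem, a group whose centre has finite index has a finite commutator subgroup.

Choosing least representatives is a first-order operation, so it is available in every model of the theory of $\M$. An interpretable set in such a model is called \emph{bounded} if its set of least representatives lies in some $[0,a]^k$.

\begin{teo}\label{nip}
Let $\M$ be an NIP expansion of $(\N,<)$, and let $G$ be a group interpretable in a model $\M^*$ of its theory. Then $G$ has a definable normal abelian subgroup $A$ of finite index, with definable subgroups
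\[0=C_0<C_1<\dots<C_r\leq A,\]
such that each $C_{i+1}/C_i$ is a $Z$-group under a definable order, and $A/C_r$ is bounded. Moreover, $A$ is elementarily equivalent as a group to
\[Z^r\times[0,a_1)\times\dots\times[0,a_s)\]
for some $Z$-group $Z$ and positive $a_j\in Z$, where $[0,a)$ carries addition modulo $a$.
\end{teo}
\begin{proof}
The group $G$ is a member of a $0$-definable family of groups $\{G_t\}_{t\in T}$. We first study this family in $\M$, where ``uniformly'' will mean independently of $t$.

Since $\M$ is NIP it does not interpret $\W$. Corollary \ref{ordered} gives uniformly definable ordered normal subgroups $H_t\leq G_t$ of finite index, and $H_t\cong\Z^{r_t}$ by the proof of Theorem \ref{structure}. The finite groups $G_t/H_t$ and $H_t/H_t^2$, with their canonical orders, form definable families. By NIP and Lemma \ref{jordan} they all embed in a single ${\rm U}(n)$. In particular $r_t\leq n$. So the construction of the convex subgroups of $H_t$ in Theorem \ref{structure} takes at most $n$ steps, and these subgroups are uniformly definable.

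The image of $G_t$ in ${\rm Aut}(H_t)\cong{\rm GL}_{r_t}(\Z)$ is finite, because $H_t$ is abelian of finite index. By the theorems of Jordan and Minkowski there is a normal subgroup $N_t\supset H_t$ of uniformly bounded index in $G_t$ which centralizes $H_t$, and such that $N_t/H_t$ is abelian and generated by $n$ elements. The commutator subgroup of $N_t$ lies in the torsion-free group $H_t$, and it is finite by Schur's theorem. So $N_t$ is abelian. It is generated by $2n$ elements, so the number of generators of $G_t$ is uniformly bounded too.

Let $A_t$ be the centre of the centralizer of $N_t$. This is a normal abelian subgroup of $G_t$ containing $N_t$. It is defined by a fixed formula, using $2n$ generators of $N_t$ as parameters.

We have found $q\in\N$ and fixed formulas such that, for every $t\in T(\M)$, suitable parameters make these formulas define:
\begin{itemize}
\item a normal abelian subgroup $A$ of $G_t$ of index at most $q$;
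\item a chain of subgroups $0=C_0<\dots<C_r\leq A$, with $r\leq n$ and $A/C_r$ finite;
\item on each $C_{i+1}/C_i$, a group order all of whose intervals $[a,b]$ are finite.
\end{itemize}
Reading ``finite'' as ``bounded'', this is a first-order condition on the parameters. So it can be met in $\M^*$ for our group $G$.

In $\M$, whenever the parameters meet the condition, each $C_{i+1}/C_i$ is isomorphic to $(\Z,+,<)$. So in $\M^*$ each $C_{i+1}/C_i$ is a $Z$-group. Also, in $\M$ the group $A$ has index at most $q$ in $G_t$, so it is generated by a uniformly bounded number $s$ of elements. It therefore has the form $\Z^r\times\Z/a_1\Z\times\dots\times\Z/a_s\Z$ with all $a_j\geq1$. Hence in $\M^*$ the group $A$ satisfies every sentence true in all groups of this form, and is elementarily equivalent to an ultraproduct of them. Such an ultraproduct has the required form, with $Z$ an ultrapower of $\Z$.
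\end{proof}

\begin{pcor}
No model of the theory of an NIP expansion of $(\N,<)$ interprets an infinite field.
\end{pcor}
\begin{proof}
If $K$ is an infinite field, a finite index subgroup of $K\rtimes K^\times$ contains a nontrivial translation and a nontrivial homothety, and these do not commute. This contradicts Theorem \ref{nip}.
\end{proof}

\end{document}
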